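\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb}

\def\RR{\mathbb{R}}
\def\MM{\mathbb{M}}
\def\eps{\varepsilon}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\Y{\mathcal{Y}}
\def\Q{\mathcal{Q}}
\def\H{\mathcal{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The nonlinear membrane energy]{The nonlinear membrane energy: variational derivation under the constraint ``$u$ is injective''}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}
\footnotesize{\sc R\'esum\'e.} Nous calculons l'\'energie de membrane lorsque les d\'eformations tridimensionnelles sont globalement injectives, pour tout exposant $p>2$. La preuve repose sur le fait qu'une limite uniforme de plongements d'une surface, si elle appartient \`a $W^{1,p}$, est limite forte de plongements lisses. La formule obtenue est fausse pour $p\leq2$.
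\end{quote}

\begin{quote}
\footnotesize{\sc Abstract.} We compute the membrane energy when the three-dimensional deformations are globally injective, for every exponent $p>2$. The proof rests on the fact that a uniform limit of embeddings of a surface, if it belongs to $W^{1,p}$, is a strong limit of smooth embeddings. The formula obtained is false for $p\leq2$.
\end{quote}

\section{Introduction}

Let $\Sigma\subset\RR^2$ be a bounded, connected, Lipschitz open set. For $\eps>0$, the cylinder
$$
\Sigma_\eps:=\Sigma\times\left]-{\eps\over2},{\eps\over2}\right[
$$
is the reference configuration of a thin elastic body. Its stored-energy function $W:\MM^{3\times3}\to[0,+\infty]$ is continuous, and $W(F)\geq C|F|^p$ for some $p>1$ and $C>0$. For $\xi\in\MM^{3\times2}$ we put $W_0(\xi):=\inf_{\zeta\in\RR^3}W(\xi\mid\zeta)$. The following conditions are in force throughout:
\begin{itemize}
\item[(C$_1$)] {\em either $\{W=+\infty\}=\{\det\leq0\}$, or else $\{W=+\infty\}=\{\det=0\}$ and $W(\xi\mid\zeta)=W(\xi\mid-\zeta)$ for all $\xi,\zeta$};
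\item[(C$_2$)] {\em $W(RF)=W(F)$ for all $R\in SO(3)$ and all $F$};
\item[(C$_3$)] {\em there is $c>0$ such that $W_0(te_1\mid te_2)\leq ct^p$ for all $t\geq1$}.
\end{itemize}
A condition on the determinant does not stop two distant parts of the body from occupying the same place. To exclude this, we define on $W^{1,p}(\Sigma_\eps;\RR^3)$
\begin{equation}\label{Eeps}
E_\eps(u):=\begin{cases}\displaystyle{1\over\eps}\int_{\Sigma_\eps}W(\nabla u)\,dx\,dx_3&\text{if $u$ is continuous and injective,}\\+\infty&\text{otherwise.}\end{cases}
\end{equation}
We prove that for $p>2$ the variational limit of $E_\eps$ as $\eps\to0$ is
\begin{equation}\label{Emem}
E_{\rm mem}(v):=\begin{cases}\displaystyle\int_\Sigma\Q W_0(\nabla v)\,dx&\text{if }v\in\A,\\+\infty&\text{otherwise.}\end{cases}
\end{equation}
Here $\Q W_0$ is the quasiconvex envelope of $W_0$, and $\A$ is the set of those $v\in W^{1,p}(\Sigma;\RR^3)$ that are locally uniform limits of continuous injective maps $\Sigma\to\RR^3$. Thus the membrane may touch itself but may not cross itself, and self-contact costs no additional energy.

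The density $\Q W_0$ was obtained by Le Dret and Raoult \cite{ldr} under polynomial growth. Anza Hafsa and Mandallena obtained it under the constraint $\det\nabla u\neq0$ in \cite{ahm1} and, building on work of Ben Belgacem, under $\det\nabla u>0$ in \cite{ahm2}. Conti and Dolzmann \cite{cd} treated $\det\nabla u=1$. Later extensions concern fracture \cite{ars,mr} and Young measures \cite{npp}. In all these works the constraint is pointwise and self-crossing is allowed. For injective deformations, Olbermann and Runa \cite{or} found obstructions in plate regimes. The membrane scaling was settled for rods in the plane by Bene\v sov\'a, Campbell, Hencl and Kru\v z\'\i k \cite{bchk}, who left thin films in $\RR^3$ as an open problem.

The statements are collected in Section 2. The convergence of (\ref{Eeps}) to (\ref{Emem}) is Theorem \ref{main}. Its main ingredient is the approximation result Theorem \ref{approx}, which is prepared in Section 3 and proved in Section 4. Theorem \ref{main} is deduced in Section 5. The appendix shows that the condition $p>2$ cannot be dropped.

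\section{Results}

\subsection{Variational convergence}
We use the convergence of Anzellotti, Baldo and Percivale \cite{abp}. Let $\pi_\eps(u):={1\over\eps}\int_{-\eps/2}^{\eps/2}u(\cdot,x_3)dx_3$. For $v\in W^{1,p}(\Sigma;\RR^3)$ set
$$
E^-(v):=\inf\,\liminf_{\eps\to0}E_\eps(u_\eps),\qquad E^+(v):=\inf\,\limsup_{\eps\to0}E_\eps(u_\eps),
$$
where the infima run over all families with $\pi_\eps(u_\eps)\to v$ in $L^p$. Both functionals are lower semicontinuous in $L^p$.

\begin{definition}
The family $E_\eps$ $\Gamma(\pi)$-converges to $E$ when $E^-=E^+=E$.
\end{definition}

\subsection{$\Gamma(\pi)$-convergence of $E_\eps$ to $E_{\rm mem}$}

\begin{theorem}\label{main}
Let $p>2$ and let {\rm(C$_1$)}, {\rm(C$_2$)}, {\rm(C$_3$)} hold. Then $E_\eps$ $\Gamma(\pi)$-converges to $E_{\rm mem}$. The recovery sequences can be taken to be smooth diffeomorphisms onto their images.
\end{theorem}

\begin{remark}
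The two cases of (C$_1$) are the settings of \cite{ahm2} and \cite{ahm1}. Those papers allow any $p>1$ and do not need (C$_2$). On the other hand, they require $W(F)\leq c_\delta(1+|F|^p)$ whenever $\det F\geq\delta$, which is stronger than (C$_3$). For instance, $|F|^p+|{\rm cof}\,F|^{p/2}+h(\det F)$ satisfies (C$_3$) whatever the growth of $h$.
\end{remark}

\begin{remark}
Suppose that $W(F)\geq C(|F|^p+(\det F)^{-q})$ with $3/p+1/q<1/2$, in the first case of (C$_1$). Maps of finite energy are then open by \cite{vm}, so injectivity is equivalent to the Ciarlet--Ne\v cas condition. Theorem \ref{main} therefore also gives the membrane limit under that condition.
\end{remark}

\subsection{Approximation by smooth embeddings}
By a smooth embedding of $\overline\Sigma$ we mean an injective $C^\infty$ immersion of a neighborhood of $\overline\Sigma$ into $\RR^3$.

\begin{theorem}\label{approx}
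Let $p>2$ and $v\in W^{1,p}(\Sigma;\RR^3)$. The following are equivalent:
\begin{itemize}
\item[(i)] $v\in\A$;
\item[(ii)] $v$ is a weak $W^{1,p}$-limit of continuous injective maps;
\item[(iii)] $v$ is a strong $W^{1,p}$-limit of smooth embeddings of $\overline\Sigma$.
\end{itemize}
\end{theorem}

Only (i)$\Rightarrow$(iii) needs a proof, since (ii)$\Rightarrow$(i) is Morrey's compact embedding.

\begin{remark}
For $p>2$, Theorem \ref{approx} answers the question on thin films asked in \cite[Section 3]{bchk}. The analogous statement is due to Iwaniec--Onninen \cite{io} and De Philippis--Pratelli \cite{dpp} for maps $\RR^2\to\RR^2$, and to \cite{bchk} for planar curves. The closure of embeddings was proposed as an admissible class by Pantz \cite{pantz}.

The recent solution \cite{oai} of the Ball--Evans problem in dimension three concerns homeomorphisms between open subsets of $\RR^3$. It does not cover non-injective limits, and we do not use it. It does, however, squeeze thin slabs and project onto a two-dimensional complex, as we do in Section 3. The use of Lipschitz strips to collapse small sets goes back to Alberti--Cs\"ornyei--Preiss \cite{acp} and Matou\v sek \cite{mat}. The innermost disc arguments and the Euler characteristic count below are standard tools of normal surface theory.
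\end{remark}

\subsection{The case $1<p\leq2$}

\begin{proposition}\label{sharp}
Let $\Sigma$ be a disc, let $1<p\leq2$ and let {\rm(C$_1$)}, {\rm(C$_2$)}, {\rm(C$_3$)} hold. There is a Lipschitz map $v\notin\A$ with $E^+(v)<+\infty$. If $p=2$, this map satisfies
$$
\int_\Sigma\Q W_0(\nabla v)\,dx<E^-(v)\leq E^+(v)<+\infty.
$$
\end{proposition}

So Theorem \ref{main} fails for every $p\leq2$, and for $p=2$ no other choice of $\A$ repairs it. We do not identify the limit in this range.

\section{Reduction to maps with polyhedral image}

This section leads to Theorem \ref{reduction}. Here and in Section 4, $p>2$ and $M$ is a closed, connected, orientable surface glued from finitely many Euclidean triangles, called faces.

\subsection{Preliminaries}
PL means piecewise linear. We use elementary PL topology freely, including Alexander's theorem that a PL sphere in $\RR^3$ bounds a PL ball.

An {\em embedding} is a continuous injective map. By Bing \cite{bing}, every embedding of a surface in $\RR^3$ is a locally uniform limit of PL embeddings. Let $\E$ be the set of uniform limits of embeddings $M\to\RR^3$, and let $\E^p:=\E\cap W^{1,p}$. A {\em near-homeomorphism} is a locally uniform limit of homeomorphisms. The set $\E$ is closed, and it is stable under composition with near-homeomorphisms of $\RR^3$ or of $M$. A continuous map of $\RR^3$ that alters only one coordinate, by a bounded amount and in a nondecreasing way, is a near-homeomorphism.

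Each $v\in W^{1,p}(M;\RR^3)$ is differentiable a.e. With $Jv:=|\partial_1v\land\partial_2v|$, the area formula $\int_XJv=\int\#(X\cap v^{-1}(y))\,d\H^2(y)$ holds for all measurable $X$ \cite{mm}. Uniform convexity gives:
\begin{itemize}
\item[(U)] if $v_k\to v$ uniformly and $\limsup\|\nabla v_k\|_p\leq\|\nabla v\|_p$, then $v_k\to v$ in $W^{1,p}$.
\end{itemize}

Let $\T$ be a triangulation of $\RR^3$, with $n$-skeleton $\T^n$. Its simplices $\sigma$ are taken relatively open. The {\em dual cell} $\sigma^*$ consists of the points whose barycentric coordinates attain their maximum at every vertex of $\sigma$. For a triangle it is an arc. For an edge $e$ it is a PL disc, bounded by the arcs dual to the adjacent triangles. Put $\Y:=\bigcup_\sigma\overline\sigma\times\sigma^*$. For $0<s<1$ the map
$$
\Theta_s:\Y\to\RR^3,\qquad\Theta_s(x,y):=(1-s)x+sy,
$$
is a PL homeomorphism. Indeed, the point with barycentric coordinates $(\beta_i)$ has the unique preimage with coordinates
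\begin{equation}\label{join}
x_i={(\beta_i-\theta)_+\over1-s},\qquad y_i={\min(\beta_i,\theta)\over s},\qquad\text{where }\sum_i\min(\beta_i,\theta)=s.
\end{equation}
Let $P_s:=\lim_{t\to0}\Theta_t\circ\Theta_s^{-1}$ be the first component of $\Theta_s^{-1}$. It is a PL near-homeomorphism, and its local Lipschitz constants stay bounded as $s\to0$. Write $\hat\sigma$ for the barycenter and $\sigma_s:=(1-s)\sigma+s\hat\sigma$. Then $P_s$ maps $\sigma_s$ homothetically onto $\sigma$, and it maps $\overline\sigma\setminus\sigma_s$ into $\partial\sigma$. By dominated convergence, $P_s\circ v\to v$ in $W^{1,p}$ as $s\to0$.

A triangle $\sigma$ of $\T$ is {\em clean} for $v$ if $v^{-1}(\sigma)$ is a finite, possibly empty, disjoint union of open triangles, each mapped affinely onto $\sigma$. These are the {\em sheets} over $\sigma$. Cleanness passes to subdivisions.

\subsection{Removal of caps}
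Let $\Gamma\subset\RR^3$ be a round circle or a finite union of open edges of a triangulation, and let $v\in\E$.

A {\em cap sequence} is a sequence of closed discs $D_k\subset M$ such that $\diam v(\partial D_k)\to0$ and $\sup_{D_k}\dist(v,\Gamma_0)\to0$ for some compact connected $\Gamma_0\subset\Gamma$. We call $v$ {\em reduced over $\Gamma$} if $\diam v(D_k)\to0$ for every cap sequence.

A {\em flattening} of $v$ is obtained as follows. Choose $y\in\Gamma$ and some components of $\{v\neq y\}$, all mapped into the component of $\Gamma$ through $y$, and replace $v$ by $y$ on them. Let $\F(v)$ be the smallest closed subset of $\E$ that contains $v$ and is stable under those flattenings which remain in $\E$. The next two properties survive flattenings and uniform limits, so they hold for every $v'\in\F(v)$:
\begin{itemize}
\item[(F$_1$)] $\diam v'(K)\leq\diam v(K)$ for all connected $K\subset M$. In particular $|\nabla v'|\leq|\nabla v|$ a.e. on any open set where $v$ is of class $W^{1,p}$.
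\item[(F$_2$)] $v'=v$ outside $v^{-1}(\Gamma)$. If $v(x)\in\Gamma$, then $v'(x)$ lies in the closure of the component of $\Gamma$ through $v(x)$.
\end{itemize}

\begin{lemma}\label{caps}
The set $\F(v)$ contains a map that is reduced over $\Gamma$.
\end{lemma}

\begin{proof}
By Ascoli's theorem $\F(v)$ is compact. Let $u$ minimize $\sum_j2^{-j}\diam u(K_j)$ over $\F(v)$, where $(K_j)$ is a base of connected open subsets of $M$. Suppose that $u$ is not reduced. Then there is a cap sequence of PL discs with $u(\partial D_k)\to y\in\Gamma_0$, and there are points $x_k\in D_k$ converging to some $x$ with $u(x)\neq y$.

Take PL embeddings $\phi_k\to u$. Take cubes $B_k$ centered at $y$ and shrinking to $y$, such that $\phi_k(\partial D_k)\subset{\rm int}\,B_k$ and $\phi_k$ is transverse to $\partial B_k$. Take tubular neighborhoods $T_k$ shrinking to $\Gamma_0$ that contain $\phi_k(D_k)$ and the doubled cube $2B_k$.

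We remove the circles of $D_k\cap\phi_k^{-1}(\partial B_k)$ one after another. An innermost one bounds a disc $D\subset D_k$, and there are two cases.
\begin{itemize}
\item[-] $\phi_k(D)$ lies outside $B_k$. Together with a disc of $\partial B_k$, it bounds a ball $Z$ whose interior misses $B_k$. We have $Z\subset T_k$ because $\RR^3\setminus T_k$ is connected. Push $Z$, with all that it contains, into $B_k$. Since $\phi_k(M)$ is embedded, the ambient homeomorphism can be supported so close to $Z$ that every point of $\phi_k(M)$ which moves ends in $B_k$.
\item[-] $\phi_k(D)$ lies in $B_k$. It cuts $B_k$ into two balls. Push the one that does not contain $\phi_k(\partial D_k)$ out of $B_k$, by a homeomorphism supported in $2B_k$.
\end{itemize}
Each move lowers the number of circles. We end with an embedding $\phi_k'$ such that $\phi_k'(D_k)\subset B_k$ and, at every point of $M$, either $\phi_k'=\phi_k$, or $\phi_k\in T_k$ and $\phi_k'\in2B_k$.

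On a compact connected subset of $\{u\neq y\}$, continuity forces the same alternative at all points when $k$ is large. Along a diagonal subsequence, each component of $\{u\neq y\}$ therefore has an eventual alternative. So $\phi_k'$ converges uniformly to a flattening $u'\in\E$ of $u$, and the component of $x$ is flattened. Since $u$ is not constant on that component, $u'$ contradicts minimality.
\end{proof}

\subsection{Creation of affine sheets}

\begin{proposition}\label{sheets}
Let $v\in\E^p$ and let $O\subset\RR^3$ be open. There are $v_k\in\E^p$ converging to $v$ in $W^{1,p}$ and, for each $k$, finitely many disjoint closed flat discs in $O$, such that:
\begin{itemize}
\item[(i)] $v_k=v$ outside $v^{-1}(O)$, and $v_k(x)$ lies in the same component of $O$ as $v(x)$ for $x\in v^{-1}(O)$. If the part of $v(M)$ in some component of $O$ lies in a plane, the part of $v_k(M)$ in that component lies in the same plane.
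\item[(ii)] The preimage under $v_k$ of each open disc is a finite disjoint union of open ellipses, each mapped affinely onto the disc.
\item[(iii)] If $S_k$ is the union of all these ellipses, then $|\{Jv>0\}\cap v^{-1}(O)\setminus S_k|\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
{\em Step 1: good points.} Let $\nu$ be the image under $v$ of Lebesgue measure on $\{Jv>0\}$. By the area formula $\nu\ll\H^2$, and for $\nu$-a.e. $y$ the following holds. The fiber $v^{-1}(y)=\{x_1,\dots,x_n\}$ is finite. Each $x_i$ is interior to a face, is a point of differentiability, and is an $L^p$-Lebesgue point of $\nabla v$. The range of each $A_i:=\nabla v(x_i)$ is the approximate tangent plane of the rectifiable set $v(M)$ at $y$.

Fix such a point. Use cylindrical coordinates $(\rho,\theta,z)$ centered at $y$ in which this plane is $\{z=0\}=\RR^2$, and put
$$
v_i(\zeta):=r^{-1}v(x_i+rA_i^{-1}\zeta),\qquad|\zeta|\leq3.
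$$
Fix a small $\kappa>0$, and then $\eta\ll\kappa/n$. There are arbitrarily small $r$ for which these $n$ ellipses are disjoint, contain $v^{-1}(B(y,2r))$, and satisfy
\begin{equation}\label{close}
|v_i(\zeta)-\zeta|\leq\eta|\zeta|,\qquad\int_{|\zeta|<3}|\nabla(v_i-\zeta)|^p+\int_{|\zeta|=1}|\partial_\theta(v_i-\zeta)|^p\leq\eta^p.
\end{equation}
The bound on the circle comes from Fubini's theorem in $r$. Rescale so that $r=1$. Let $\Gamma$ be the unit circle of the plane and $B:=\overline B(y,1+5\kappa)$. In this proof $C$ depends only on $p$.

{\em Step 2: monotone boundary curves.} Let $\theta_i(\theta)$ be the polar angle of $v_i(e^{i\theta})$. By (\ref{close}), the set $Z:=\bigcup_i\theta_i(\{\theta_i'<0\})$ has length at most $Cn\eta$. Let $\omega$ be the degree one map of the circle with $\omega(0)=0$ whose derivative is a constant multiple of the indicator of the complement of $Z$. Then $\omega'\leq2$, $|\omega-{\rm id}|\leq\kappa$, and each $\omega\circ\theta_i$ is monotone.

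Let $P$ be the composition of the following three maps, applied in this order:
\begin{itemize}
\item[-] the first alters only $z$, and sets it to $0$ on $\{\rho\leq1+\kappa,\ |z|\leq\kappa\}$;
\item[-] the second alters only $\theta$, and replaces it by $\omega(\theta)$ on $\{|\rho-1|\leq\kappa,\ |z|\leq\kappa\}$;
\item[-] the third alters only $\rho$, and sets it to $1$ on $\{|\rho-1|\leq\kappa,\ |z|\leq\kappa\}$.
\end{itemize}
We cut each of them off within distance $2\kappa$ of the indicated set, keeping it monotone in its coordinate and preserving $\{z=0\}$. Then $P$ is a $C$-Lipschitz near-homeomorphism supported in $B$. The map $P\circ v_i$ sends $\{|\zeta|\leq1\}$ into the flat unit disc and $\{|\zeta|\geq1\}$ into $\{\rho\geq1\}$. It sends the unit circle onto $\Gamma$ with angle $\omega\circ\theta_i$.

{\em Step 3: blow-up of the centers.} Let $0<t<1$. Compose $P\circ v$ on the left with a near-homeomorphism supported in $B\cap\{\rho\leq1\}$ that replaces $\rho$ by $\min(\rho/t,1)$ on the flat unit disc. Compose it on the right, in each ellipse, with the radial homeomorphism that maps the radii $[0,1-\kappa]$ and $[1-\kappa,1]$ affinely onto $[0,t]$ and $[t,1]$.

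Since $\nabla v_i(0)$ is the identity and $P\circ v_i$ vanishes only at $0$, the polar angle of $P\circ v_i(\rho e^{i\theta})$ extends continuously to $\rho=0$. Hence, as $t\to0$, these maps converge uniformly to some $\hat v\in\E$. This map equals $\zeta/(1-\kappa)$ for $|\zeta|\leq1-\kappa$, sends each ring $R_i:=\{1-\kappa\leq|\zeta|\leq1\}$ into $\Gamma$, and equals $P\circ v$ elsewhere. Its energy on the rings may be infinite.

{\em Step 4: replacement on the rings.} Let $\check v\in\F(\hat v)$ be reduced over $\Gamma$. No flattening changes the values on $\partial R_i$. For the inner circle this follows from (F$_2$) and continuity. On the outer circle the map is monotone, so a flattening either leaves it unchanged or makes it constant. The latter is impossible, since $R_i$ provides a homotopy in $\Gamma$ to the inner circle.

Let $\vartheta$ be the angle of $\check v$ on $R_i$. Let $\vartheta'$ interpolate linearly along the radii between the boundary values $\theta$ and $\omega\circ\theta_i$. We claim that $\vartheta'$ is a uniform limit of functions $\vartheta\circ h$, where $h$ is a homeomorphism of $R_i$ fixing $\partial R_i$.

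To see this, fix $m$. Approximate $\vartheta$ by a smooth circle-valued function with strictly monotone boundary values, and pick $m$ almost equally spaced regular values. Each level set consists of one arc across $R_i$ and of closed curves. These curves bound discs in $R_i$, because the function has degree one on the core of $R_i$. As $\check v$ is reduced, the oscillation on those discs tends to $0$ with the approximation error. So between two consecutive arcs, $\vartheta$ is within $O(1/m)$ of their levels. The radial interpolation of the approximate boundary values has level arcs with the same endpoints, and between them $\vartheta'$ has the same property. A homeomorphism $h$ carrying the second family of arcs onto the first proves the claim.

Thus the map $v'$ obtained from $\check v$ by putting $e^{i\vartheta'}$ on each ring lies in $\E$.

{\em Step 5: estimates.} On $R_i$ we have $|\nabla v'|\leq C(1+|\theta_i'|)$. For $|\zeta|>1$ we have $|\nabla v'|\leq C|\nabla v_i|$ by (F$_1$), and $v'=v$ for $|\zeta|\geq1+6\kappa$. So (\ref{close}) gives $\int_{|\zeta|<3}|\nabla v'-\nabla v_i|^p\leq C\kappa$. In the original variables,
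$$
\int_M|\nabla v'-\nabla v|^p\leq C\kappa\int_{v^{-1}(B)}|\nabla v|^p.
$$
Moreover the ellipses $\{|\zeta|<1-\kappa\}$ fill $v^{-1}(B)$ up to a fraction $C\kappa$ of its measure.

By the Vitali--Besicovitch theorem, finitely many disjoint such balls $B\subset O$, of radius at most $\kappa$, cover $O$ up to $\nu$-measure $\kappa$. Each modification involves only its own ball and the preimage of that ball, so they can all be performed together. Now let $\kappa\to0$.
\end{proof}

\subsection{Collapse of small sets}
Write $\med$ for the median of three numbers. Given PL functions $\gamma:\RR\to\RR$ and $\lambda:\RR^3\to[0,1]$, with $\lambda$ $1$-Lipschitz, the {\em squeeze}
$$
y_2\mapsto\med\big(y_2-\lambda(y),\ \gamma(y_1),\ y_2+\lambda(y)\big)
$$
is a PL near-homeomorphism of $\RR^3$. It sends $\{|y_2-\gamma(y_1)|\leq\lambda\}$ into $\{y_2=\gamma(y_1)\}$. The Erd\H os--Szekeres theorem, applied in the coordinates $y_1\pm y_2$, gives:
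\begin{itemize}
\item[(ES)] among $N$ points of the plane, at least $\sqrt N$ lie on a $1$-Lipschitz PL graph over one of the two axes.
\end{itemize}
Removing such points lowers $\sqrt N$ by at least $1/2$. So at most $2\sqrt N$ removals exhaust the set.

\begin{lemma}\label{small}
Let $K_0$ be a compact subset of an open set $O\subset\RR^3$, and let $\eta>0$. There is $a>0$ with the following property. For every compact $K\subset K_0$ with $\H^2(K)<a$, there is a $4$-Lipschitz PL near-homeomorphism $T$, supported in $O$ and preserving $O$ and $y_3$, such that $|T-{\rm id}|\leq\eta$ and $T(K)\subset G\times\RR$ for a one-dimensional polyhedron $G\subset\RR^2$.
\end{lemma}

\begin{proof}
Fix a PL cut-off $\chi$, compactly supported in $O$ and equal to $1$ near $K_0$. Cover the projection of $K$ on the $(y_1,y_2)$-plane by $N$ squares of half-side $r$, with $Nr^2<a$. Choose a graph through at least $\sqrt N$ of the centers, and squeeze onto it with $\lambda=2r\chi$, exchanging $y_1$ and $y_2$ if necessary.

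Where $\chi=1$, this acts as a planar map that is $1$-Lipschitz for the maximum norm. It sends the chosen squares into the graph, and the other squares into squares of the same size. Repeat with the remaining squares. After at most $2\sqrt N$ steps all squares are collapsed. The total displacement is at most $4\sqrt a$, so for small $a$ the points of $K$ never leave $\{\chi=1\}$. For the maximum norm, the composition has Lipschitz constant at most $(1+2r\,{\rm Lip}\,\chi)^{2\sqrt N}$, which is at most $2$ for small $a$.
\end{proof}

The bound $4$ is too crude where $\nabla v$ has rank one. There we need a nearly isometric collapse.

\begin{lemma}\label{rankone}
Let $v\in\E^p$ and $X_1:=\{{\rm rank}\,\nabla v=1\}$. There are $v_k\in\E^p$ converging to $v$ in $W^{1,p}$, and one-dimensional polyhedra $G_k$, such that $|X_1\setminus v_k^{-1}(G_k)|\to0$.
\end{lemma}

\begin{proof}
Fix $\delta\in]0,1/2[$. Call a compact set $A\subset\RR^3$ {\em thin} if there are orthonormal coordinates in which the following holds for $j=2$ and for $j=3$: $A$ can be covered by finitely many slabs $\{|y_j-\gamma(y_1)|\leq t\}$, with $\gamma$ PL and $\delta$-Lipschitz, and with $\sum t$ arbitrarily small. We write $\Delta$ for increments between two points.

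{\em Step 1.} By the theorems of Lusin and Egorov, $X_1$ is, up to a set of small measure, a finite union of compact sets $X$ of the following kind. There are orthonormal coordinates in $\RR^3$, a direction in the face containing $X$, and $c>0$, such that the components $v^1,v^2,v^3$ of $v$ satisfy
$$
|\Delta v^1|\geq c|\Delta x|,\qquad|\Delta v^j|\leq{\delta\over2}|\Delta v^1|\quad(j=2,3)
$$
for any two points of $X$ on a line with that direction.

Since $\H^2(v(X))=0$, its projection on the $(y_1,y_j)$-plane is covered by $N$ rectangles of half-sides $r$ and $\delta r$, with $r\sqrt N$ as small as we wish. By (ES) in the coordinates $(y_1,y_j/\delta)$, the set $v(X)$ is covered by at most $2\sqrt N$ slabs of two kinds:
$$
\{|y_j-\gamma(y_1)|\leq2\delta r\},\ {\rm Lip}\,\gamma\leq\delta;\qquad\{|y_1-\gamma(y_j)|\leq2r\},\ {\rm Lip}\,\gamma\leq1/\delta.
$$
Suppose that two points of $X$ on one of our lines are mapped into the same slab of the second kind. Then $|\Delta v^1|\leq4r+|\Delta v^1|/2$, so $|\Delta x|\leq8r/c$. By Fubini's theorem, the part of $X$ mapped into slabs of the second kind has measure $O(r\sqrt N)$.

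Use a sequence of such coverings with $\sum r\sqrt N$ small, and keep the points that are always mapped into slabs of the first kind. This gives a compact subset of $X$, of almost full measure, with thin image. Passing to compact subsets, we obtain finitely many {\em disjoint} thin sets $A_l$ with $|X_1\setminus v^{-1}(\bigcup A_l)|<\delta$.

{\em Step 2.} Fix one set $A_l$ and its coordinates. Consider maps $y_2\mapsto h(y_1,y_2)$, with $h$ nondecreasing in $y_2$ and $|\Delta h|\leq\max(|\Delta y_2|,\delta|\Delta y_1|)$. This class is stable under composition. It contains the squeezes with constant $\lambda$ and $\delta$-Lipschitz $\gamma$. Each of its maps sends a slab of the above form into a slab of the same form and width. So we may squeeze the slabs covering $A_l$ one after another. We obtain a PL map $h$ of the class, with $|h-y_2|\leq\sum t$, that sends $A_l$ into finitely many sets $\{y_2=\gamma(y_1)\}$.

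Before choosing the slabs, fix a $\delta$-Lipschitz PL function $\lambda$ with values in $[0,\delta]$, positive near $A_l$. Take its support in a small neighborhood of $A_l$, these neighborhoods being disjoint. Replace $h$ by $\med(y_2-\lambda,h,y_2+\lambda)$. If $\sum t$ is small, this changes nothing near $A_l$, and the resulting near-homeomorphism of $\RR^3$ is $(1+\delta)$-Lipschitz.

Do the same with $y_3$, and for every $l$. We get a $(1+\delta)^2$-Lipschitz PL near-homeomorphism $P$, with $|P-{\rm id}|\leq2\delta$, that maps $\bigcup A_l$ into a one-dimensional polyhedron. By (U), $P\circ v\to v$ in $W^{1,p}$ as $\delta\to0$.
\end{proof}

\subsection{The reduction theorem}

\begin{theorem}\label{reduction}
Every $v\in\E^p$ is a $W^{1,p}$-limit of maps $v_k\in\E^p$ such that, for some triangulation $\T_k$, we have $v_k(M)\subset\T_k^2$ and all triangles of $\T_k$ are clean for $v_k$.
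\end{theorem}

\begin{proof}
Call a sequence $(v_k,\T_k)$ {\em $n$-admissible} if $v_k\in\E^p$, $v_k\to v$ in $W^{1,p}$, $v_k(M)\subset\T_k^n$ and $|X_1\setminus v_k^{-1}(\T_k^1)|\to0$. Lemma \ref{rankone} provides a $3$-admissible sequence. Starting from an $n$-admissible sequence with $n\in\{3,2\}$, we construct a $2$-admissible one, whose triangles are all clean if $n=2$. Applying this twice proves the theorem.

For an $n$-simplex $\sigma$, let $O_\sigma$ be the open star of $\hat\sigma$ in the barycentric subdivision. These sets are disjoint, and $O_\sigma$ meets the $n$-skeleton exactly in $\sigma$.

{\em Step 1.} Apply Proposition \ref{sheets} to $v_k$ in $\bigcup O_\sigma$, with an error tending to $0$ as $k\to\infty$. Subdivide $\T_k$ so that polygons which nearly fill the discs become unions of clean triangles. The new sequence, still written $(v_k,\T_k)$, is $n$-admissible.

Call an $n$-simplex {\em bad} unless it is a clean triangle, and let $Z_k$ be the preimage of the bad simplices. The measure of $Z_k\cap X_1$ tends to $0$ by admissibility. The measure of $Z_k\cap\{Jv>0\}$ tends to $0$ by Proposition \ref{sheets}(iii) and strong convergence. On the rest of $Z_k$ we have $\nabla v=0$ a.e. Hence
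\begin{equation}\label{bad}
\int_{Z_k}|\nabla v_k|^p\to0.
\end{equation}

{\em Step 2.} Fix $k$, write $u:=v_k$, and let $s>0$ be small. Apply Proposition \ref{sheets} to $u$ in the sets $O_\sigma$ with $\sigma$ bad. This gives a map $\tilde u$ and a union of ellipses $S$. For bad $\sigma$, the compact set $K_\sigma:=\tilde u(M\setminus S)\cap\overline{\sigma_{s/2}}$ satisfies
$$
\H^2(K_\sigma)\leq\int_{u^{-1}(\sigma)\setminus S}J\tilde u,
$$
and this can be made as small as we wish. Apply Lemma \ref{small} in each such $O_\sigma$, with coordinates in which $\sigma\subset\{y_3=0\}$ if $n=2$. Call the resulting map $T$. We arrange that $|\tilde u-u|$ and $|T-{\rm id}|$ are much smaller than $s$, and we put
$$
w:=P_s\circ T\circ\tilde u\in\E^p.
$$
The PL map $P_s\circ T$ sends $\sigma\setminus\sigma_{s/2}$ into $\partial\sigma$. So it sends $\tilde u(M\setminus S)\cap\sigma$ into a polyhedron $L_\sigma$ of dimension $n-1$.

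If $n=3$, the images of the flat discs are also contained in a two-dimensional polyhedron. Therefore $w(M)$ lies in the $2$-skeleton of a subdivision.

If $n=2$, subdivide so that each $L_\sigma$ lies in the $1$-skeleton and $P_s\circ T$ is simplicial on $\overline\sigma$. The preimage under $P_s\circ T$ of a new triangle in $\sigma$ is a union of triangles mapped affinely onto it. These miss $\tilde u(M\setminus S)$, which contains the boundary circles of the discs. So each of them lies inside a disc or misses $\tilde u(M)$, and the new triangle is clean for $w$. Triangles that were clean for $u$ remain clean.

Outside $Z_k$ we have $w=P_s\circ u$, and $P_s$ preserves the $1$-skeleton. On $u^{-1}(\sigma_{2s})$, for bad $\sigma$ and $s\leq1/4$, we have $|\nabla w|\leq8|\nabla\tilde u|$. On the rest of $Z_k$, whose measure tends to $0$ with $s$, the same bound holds with a constant depending only on $\T_k$. Thus
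$$
\limsup_{s\to0}\int_M|\nabla w-\nabla u|^p\leq9^p\int_{Z_k}|\nabla u|^p,
$$
and $w\to u$ uniformly. By (\ref{bad}), a diagonal sequence has the required properties.
\end{proof}

\section{Proof of Theorem \ref{approx}}

In Sections 4.1--4.4 we prove the following statement on the closed surface $M$.

\begin{theorem}\label{closed}
Every $v\in\E^p$ is a $W^{1,p}$-limit of PL embeddings of $M$.
\end{theorem}

By Theorem \ref{reduction} we may assume that $v(M)\subset\T^2$ and that all triangles are clean. Fix $\delta>0$. By (U), it suffices to find a PL embedding within $C\delta$ of $v$ whose energy $\int|\nabla\cdot|^p$ exceeds that of $v$ by at most $C\delta$.

Subdivide $\T$ to mesh less than $\delta$. By Lemma \ref{caps}, (F$_1$) and (F$_2$), we may assume that $v$ is reduced over the union of the open edges that meet $v(M)$. Fix $s$ so small that $\int|\nabla(P_s\circ v)|^p\leq\int|\nabla v|^p+\delta$.

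If $(w,g):M\to\Y$ is a PL embedding, then the maps $(1-t)w+tg$ are PL embeddings into $\RR^3$, and they converge to $w$ in $W^{1,\infty}$ as $t\to0$. So it is enough to construct such a pair with
\begin{equation}\label{goal}
|w-v|\leq C\delta,\qquad\int_M|\nabla w|^p\leq\int_M|\nabla(P_s\circ v)|^p+\delta.
\end{equation}
We identify $\RR^3$ with $\Y$ through $\Theta_s$. Thus $\RR^3$ is the union of the {\em handles} $H_\sigma:=\overline\sigma\times\sigma^*$, and $P_s$ is the first component.

\subsection{Flat sheets}
We use the following special case of a theorem of Craggs \cite{craggs}.

\smallskip
{\em Let $f_k$ be PL embeddings of a closed triangle $\Delta\subset\RR^3$ that converge uniformly to the inclusion. Then there are PL homeomorphisms $h_k$ of $\RR^3$, converging uniformly to the identity and supported in neighborhoods shrinking to $\Delta$, such that $h_k\circ f_k$ is the inclusion for large $k$.}
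\smallskip

For each triangle $\sigma$, let $\nu_\sigma$ be the vector from $\hat\sigma$ to the barycenter of one of the two adjacent tetrahedra.

\begin{lemma}\label{flat}
There are PL embeddings $\phi_k\to v$ such that, on each sheet over each triangle $\sigma$, we have $\phi_k=v+c\,\nu_\sigma$ on the preimage of $\sigma_{1/k}$. Here $c$ is a constant depending on $k$ and on the sheet, with $0<c<1/k^2$.
\end{lemma}

\begin{proof}
Start from any PL embeddings converging to $v$. Over a closed triangle in $\sigma$, the sheets give $n$ disjoint embeddings that converge to the inclusion. We show by induction on $n$ that small homeomorphisms, supported near this triangle, turn them into translations along $\nu_\sigma$ over any smaller triangle.

Craggs's theorem makes the first embedding the inclusion. Over a slightly smaller triangle, each of the others then lies strictly above or strictly below it. Fix $\zeta>0$. There is a PL homeomorphism, moving points along $\nu_\sigma$ by $O(\zeta)$, that fixes the first sheet and translates the upper and lower groups by $\pm\zeta\nu_\sigma$. Apply the induction hypothesis to each group. The supports involved are eventually disjoint from each other and from the first sheet. Then let $\zeta\to0$ slowly.

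A last small push makes all the constants positive, and a diagonal argument concludes.
\end{proof}

We call the preimages of $\sigma_{1/k}$ in the sheets the {\em flat parts}. Write $\phi=\phi_k=(w_\phi,g_\phi)$ with $k$ large. By (\ref{join}), $w_\phi=P_s\circ v$ on the flat parts. The surface $\phi(M)$ misses the handles of the tetrahedra. For a triangle $\sigma$ we have $\phi^{-1}(H_\sigma)=v^{-1}(\overline{\sigma_s})$, and on this set $g_\phi$ is constant on each sheet, with distinct values on distinct sheets.

Fix an edge $e$, identified with an interval by arclength. The surface $\phi(M)$ meets $\overline e\times\partial e^*$ in segments $\overline e\times\{\text{point}\}$, one for each sheet over a triangle adjacent to $e$. We call their preimages the {\em sides}.

\subsection{Normal position along an edge}
Let $N$ be a compact PL neighborhood of $v^{-1}(H_e)$ in $M\setminus\bigcup_\sigma v^{-1}(\sigma_s)$, the union being over the triangles. Choose it so small that $v(N)$ lies in the union of $e$ and the adjacent open triangles. Then $N$ does not depend on $k$, the sides lie in $\partial N$, and $\phi^{-1}(H_e)\subset N$ for large $k$.

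Divide $e$ into $m$ almost equal intervals at levels $t_j$ that are generic for $\phi$. The preimage of the {\em wall} $\{t_j\}\times e^*$ consists of circles and of arcs joining two different sides. Call a circle {\em trivial} if it bounds a disc in $N$.

In a flat part, the preimage of a wall is a segment ending on a side. So a flat part meets no circle. Since it is connected and not contained in $N$, it also misses the discs bounded by trivial circles. Hence, for fixed $m$ and $k\to\infty$, these discs form cap sequences for $v$, and the images of their boundaries tend to the point where the wall meets $e$. Because $v$ is reduced, their images under $\phi$ lie in small balls around these points, with radii tending to $0$.

An innermost trivial circle bounds a disc whose image, together with a disc of the wall, encloses a ball. Push this ball and its contents across the wall. This lowers the number of circles, and it changes $\phi$ only within the small balls. Repeating the move, we may assume that {\em there are no trivial circles}. We still have $\phi_k\to v$, and $\phi$ is unchanged near the sides.

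Cut $N$ along all the arcs and circles. Give each piece the index
$$
\text{Euler characteristic}-\tfrac12\,(\text{number of arcs in its boundary}).
$$
The indices add up to the Euler characteristic of $N$. A piece of positive index is a component of $N$ or a disc containing an endpoint of a side. So the number of pieces of nonzero index is bounded independently of $m$ and $k$. A piece of index $0$ that lies between two consecutive walls and meets both is an annulus, or a rectangle with one arc on each wall.

Call an interval $I$ between two consecutive walls {\em good} if every component of $\phi^{-1}(I\times e^*)$ that meets both walls is such an annulus or rectangle. All other intervals, including the two end intervals, are {\em bad}. The number of bad intervals is bounded independently of $m$ and $k$.

\subsection{Modification over a good interval}
Let $I=[a,b]$ be good, and write
$$
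Y:=\phi^{-1}(I\times e^*)=Y_\times\cup Y_-\cup Y_+.
$$
Here $Y_\times$ is the union of the components that meet both walls, $Y_-$ is the union of those that miss the wall over $b$, and $Y_+$ is the rest. The images of these pieces may be knotted and linked. We do not untangle them. Instead we make room between reflected copies of them.

Put $h:=(w_\phi-a)/(b-a)$. Identify $Y_\times$ with $L\times[0,1]\ni(x,\tau)$, where $L$ is a compact PL $1$-manifold, in such a way that $h=\tau$ at both ends and near the sides. For large $k$, the function $u:=P_s\circ v$ takes values in $e$ on $Y$, and $u-w_\phi\to0$ uniformly as $k\to\infty$.

Fix $\kappa\ll b-a$. For large $k$, the function
$$
\med\Big(0,\ {u-a-\kappa\over b-a-2\kappa},\ 1\Big)
$$
equals $0$ for $\tau\leq3\tau_0$ and $1$ for $\tau\geq1-3\tau_0$, with some $\tau_0>0$. Near the sides it is PL and nondecreasing in $\tau$. Approximate it in $W^{1,p}$ by a PL function with values in $[0,1]$, without changing it near the sides or near the ends of $L\times[2\tau_0,1-2\tau_0]$. Then take a convex combination with a small multiple of the normalized parameter. We obtain a PL function $f$ on $L\times[2\tau_0,1-2\tau_0]$ with the following properties:
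\begin{itemize}
\item[-] $f=0$ and $f=1$ on the two ends, and $0<f<1$ elsewhere;
\item[-] $f$ is strictly increasing in $\tau$ for $x$ in a neighborhood $V$ of $\partial L$, and its slope in $\tau$ along the sides is at most $1+o(1)$;
\item[-] $(b-a)^p\int|\nabla f|^p\leq(1+o(1))\int_{Y_\times}|\nabla u|^p+o(1)$.
\end{itemize}
Here $o(1)$ refers to the limits $k\to\infty$ and then $\kappa\to0$.

Choose a PL collar $\gamma:L\times[0,1]\to e^*$ of the curves on the first wall. That is, $\gamma$ is an embedding with $\gamma(x,0)=g_\phi(x,0)$ and $\gamma^{-1}(\partial e^*)=\partial L\times[0,1]$. Choose a PL function $d:L\to[0,1]$ that vanishes exactly on $\partial L$ and equals $1$ outside $V$.

Split $I$ into five consecutive intervals $I_1,\dots,I_5$, all but $I_3$ of length $\mu$. Let $\ell_i:[0,1]\to I_i$ be the increasing affine bijections. Split $[0,1]$ into five parts at $\tau_0$, $2\tau_0$, $1-2\tau_0$ and $1-\tau_0$. On each part, let $\tilde\tau\in[0,1]$ be the rescaled parameter. On the five corresponding parts of $Y_\times$, define $(w,g)$ by
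$$
\begin{array}{lll}
(1)&w=\ell_1(h(x,\tilde\tau)),&g=g_\phi(x,\tilde\tau);\\[1mm]
(2)&w=\ell_2(1-h(x,1-\tilde\tau)),&g=g_\phi(x,1-\tilde\tau);\\[1mm]
(3)&w=\ell_3(f(x,\tau)),&g=\gamma(x,\min(\tilde\tau,d(x)));\\[1mm]
(4)&w=\ell_4(\tilde\tau),&g=\gamma(x,\min(1-\tilde\tau,d(x)));\\[1mm]
(5)&w=\ell_5(h(x,\tilde\tau)),&g=g_\phi(x,\tilde\tau).
\end{array}
$$
Put $(w,g):=(\ell_1\circ h,g_\phi)$ on $Y_-$ and $(w,g):=(\ell_5\circ h,g_\phi)$ on $Y_+$.

These formulas match at the junctions, and they agree with $\phi$ on the two walls. The five blocks lie over distinct intervals. Blocks (1), (2) and (5), together with $Y_\pm$, are compressed or reflected copies of parts of $\phi(Y)$. In block (4), $w$ determines $\tilde\tau$ and $g$ determines $x$. In block (3), $g$ determines $x$, and then $\tau$ is determined by $g$ if $x\notin V$ and by $w$ if $x\in V$. Hence $(w,g)$ is a PL embedding of $Y$ into $I\times e^*$.

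It meets $I\times\partial e^*$ only along the sides. There $g$ is unchanged and $w$ is strictly increasing. Outside block (3), $|\nabla w|=O(\mu)$ as $\mu\to0$.

\subsection{End of the proof of Theorem \ref{closed}}
Perform this modification over all good intervals, and keep $\phi$ over the bad ones. Then compose $w$ with the PL homeomorphism of $\overline e$ that has slope $\mu$ on the bad intervals and constant slope on the good ones. This constant is $1+O(1/m)$.

From now on, $o(1)$ refers to the successive limits $\mu\to0$, $k\to\infty$, $\kappa\to0$, $m\to\infty$. We have
$$
\int_{\phi^{-1}(H_e)}|\nabla w|^p\leq(1+o(1))\int_{v^{-1}(H_e)}|\nabla(P_s\circ v)|^p+o(1).
$$
On each side, $w=q\circ P_s\circ v$, where $q$ is an increasing PL homeomorphism of $\overline e$ with $q'\leq1+o(1)$. Since $q'$ has mean $1$, it follows that $q\to{\rm id}$ in $W^{1,p}$.

Do this for every edge. On each component of $v^{-1}(\overline{\sigma_s})$, with $\sigma$ a triangle, keep $g=g_\phi$ and extend $w$ from the boundary by coning from the barycenter. This gives a PL homeomorphism onto $\overline\sigma$ that tends to $P_s\circ v$ in $W^{1,p}$. On the preimages of the vertex handles keep $\phi$; there $w$ is locally constant.

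The pair $(w,g)$ is injective on the preimage of each handle. It meets the interfaces between handles in the same sets as $\phi$, with the same preimages. So it is a PL embedding $M\to\Y$. Finally, $w$ and $w_\phi$ always lie in a common closed simplex. Thus (\ref{goal}) holds.\hfill$\square$

\subsection{Return to $\Sigma$}
Let $v\in\A$. The flow of a smooth vector field transverse to $\partial\Sigma$ gives diffeomorphisms $\Phi_t$ of $\RR^2$ with $\Phi_t\to{\rm id}$ in $C^1$ and $\Phi_t(\overline\Sigma)\subset\Sigma$. Then $v\circ\Phi_t\to v$ in $W^{1,p}$. So it suffices to approximate $v$ in the interior of a compact connected polygonal domain $\Sigma'\subset\Sigma$.

A PL embedding of $\Sigma'$ extends to a PL embedding of $\Sigma'\times[0,1]$. Its restriction to $\partial(\Sigma'\times[0,t])$, for small $t$, embeds the double $M$ of $\Sigma'$. Hence the doubled map $v:M\to\RR^3$ lies in $\E^p$. By Theorem \ref{closed}, $v$ is a $W^{1,p}(\Sigma')$-limit of PL embeddings $\psi$.

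Extend such a $\psi$ to a PL embedding $\Psi$ of $\Sigma'\times[0,1]$. By \cite[Theorem A]{cdv}, a PL homeomorphism of a domain of $\RR^3$ is a $W^{1,p}$-limit of $C^\infty$ diffeomorphisms. By Fubini's theorem, $\Psi(\cdot,t)$ is a $W^{1,p}$-limit of smooth embeddings of ${\rm int}\,\Sigma'$ for a.e. $t$. Since $\Psi(\cdot,t)\to\psi$ in $W^{1,p}$ as $t\to0$, Theorem \ref{approx} follows.\hfill$\square$

\section{Proof of Theorem \ref{main}}

The function $W_0$ is continuous and coercive, it is finite exactly on the matrices of rank $2$, and by (C$_2$) it depends only on $\xi^T\xi$. Following Pipkin \cite{pipkin}, we consider its monotone envelope
$$
\widehat W(\xi):=\inf\{W_0(\eta):\eta^T\eta>\xi^T\xi\}=\min\{W_0(\eta):\eta^T\eta\geq\xi^T\xi\}.
$$
The first expression is upper semicontinuous and the second is lower semicontinuous. So $\widehat W$ is continuous. It is nondecreasing in $\xi^T\xi$, it satisfies $\widehat W\leq W_0$, and by (C$_3$)
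$$
C|\xi|^p\leq\widehat W(\xi)\leq c(1+|\xi|)^p.
$$
Hence $\Q\widehat W$ is continuous, obeys the same bounds and is given by Dacorogna's formula \cite{dac}.

Moreover $\Q\widehat W=\Q W_0$. Indeed, affine boundary values of operator norm less than $1$ extend to a planar Lipschitz map with gradient in $O(2)$ a.e. \cite{dm}. So if $\eta^T\eta>\xi^T\xi$, there is a Lipschitz map $z$ with boundary values $\xi x$ and $\nabla z^T\nabla z=\eta^T\eta$ a.e. Every quasiconvex function below $W_0$ is therefore below $\widehat W$.

It remains to prove:
\begin{itemize}
\item[(a)] $E_{\rm mem}\leq E^-$;
\item[(b)] $E^+\leq E_{\rm mem}$.
\end{itemize}

\subsection{Proof of (a)}
Let $\pi_\eps(u_\eps)\to v$ in $L^p$ with $\ell:=\liminf E_\eps(u_\eps)<+\infty$, and pass to a subsequence that realizes this limit. By coercivity and Poincar\'e's inequality, $u_\eps(x,\eps x_3)\to v(x)$ in $L^p(\Sigma_1)$. Along a further subsequence, the slices $u_\eps(\cdot,\eps x_3)$ converge to $v$ in $L^p(\Sigma)$ for a.e. $x_3$. By Fatou's lemma, for a suitable $x_3$ some subsequence $(v_k)$ of these slices satisfies
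\begin{equation}\label{slice}
v_k\text{ is continuous and injective},\qquad v_k\rightharpoonup v\text{ in }W^{1,p},\qquad\lim\int_\Sigma W_0(\nabla v_k)\leq\ell.
\end{equation}
So far any $p>1$ is allowed. For $p>2$ the convergence is uniform, so $v\in\A$. Finally $\int\Q W_0(\nabla v)\leq\ell$ by the lower semicontinuity theorem of Acerbi and Fusco \cite{af}.\hfill$\square$

\subsection{Proof of (b)}
We need two lemmas. The first half of the proof of the next one adapts \cite[Section 3]{ahm1}.

\begin{lemma}\label{thick}
For any $p>1$ and any smooth embedding $v$ of $\overline\Sigma$, we have $E^+(v)\leq\int_\Sigma\widehat W(\nabla v)$.
\end{lemma}

\begin{proof}
Let $\delta>0$. By (C$_1$), near each point of $\overline\Sigma$ there is a constant vector $\zeta$ with $\det(\nabla v\mid\zeta)>0$ and $W(\nabla v\mid\zeta)<W_0(\nabla v)+\delta$. The condition on the determinant is convex in $\zeta$, so finitely many of these vectors can be glued by a partition of unity. The values of $W$ are bounded independently of the partition, and the transition region can be given arbitrarily small measure. This yields a smooth field $b$ with $\det(\nabla v\mid b)>0$ and $\int W(\nabla v\mid b)\leq\int W_0(\nabla v)+C\delta$. For small $\eps$, the map $u_\eps:=v+x_3b$ is a diffeomorphism of $\Sigma_\eps$ onto its image, and $\pi_\eps(u_\eps)=v$. Thus
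\begin{equation}\label{first}
E^+(v)\leq\int_\Sigma W_0(\nabla v).
\end{equation}

Apply the same gluing to the convex condition $G>\nabla v^T\nabla v$ on symmetric matrices. It gives a smooth metric $G$ satisfying this condition, along which $W_0$ has integral at most $\int\widehat W(\nabla v)+C\delta$. By the Nash--Kuiper theorem \cite{nash,kuiper}, a strictly short embedding of a compact Riemannian surface into $\RR^3$ is a uniform limit of isometric $C^1$ embeddings. We use it on a smooth domain slightly larger than $\Sigma$, and then mollify. We obtain smooth embeddings $v_k\to v$ with $\nabla v_k^T\nabla v_k\to G$ uniformly. Apply (\ref{first}) to $v_k$ and use the lower semicontinuity of $E^+$.
\end{proof}

The second lemma replaces an arbitrary test function by a reparametrization. It is close in spirit to the results of Petrunin and Stadler \cite{ps} on saddle maps.

\begin{lemma}\label{short}
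Let $B$ be the unit disc, let $\xi$ have rank $2$, and let $z\in W^{1,\infty}(B;\RR^3)$ equal $\xi x$ on $\partial B$. There is a Lipschitz map $h:\overline B\to\overline B$, which is a uniform limit of homeomorphisms fixing $\partial B$, such that $(\xi\nabla h)^T(\xi\nabla h)\leq\nabla z^T\nabla z$ a.e.
\end{lemma}

\begin{proof}
Orthogonal projection onto the range of $\xi$ does not increase $G:=\nabla z^T\nabla z$. So we may regard $z$ and $\xi$ as $\RR^2$-valued. Let $\varrho$ be a convex $C^1$ function with $\varrho=0$ on $]-\infty,0]$ and $0<\varrho'\leq1$ on $]0,+\infty[$. The function $S\mapsto\tr\varrho(S)$ is convex and nondecreasing on symmetric matrices. Hence $F\mapsto\tr\varrho(F^TF-G)$ is convex. Let $z_j$ minimize
$$
\int_B{1\over j}|\nabla y|^2+\tr\varrho(\nabla y^T\nabla y-G)
$$
over $y\in z+W^{1,2}_0$. Both components of $z_j$ solve the same equation ${\rm div}(A\nabla\,\cdot)=0$, where $A:=j^{-1}I+\varrho'(\nabla z_j^T\nabla z_j-G)$ is symmetric, bounded and uniformly elliptic. In particular $z_j$ is continuous on $\overline B$.

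By a theorem of Alessandrini and Nesi \cite{an}, such a pair of solutions is a homeomorphism as soon as it maps $\partial B$ homeomorphically onto a convex curve. So $z_j$ is a homeomorphism of $\overline B$ onto $\xi\overline B$. Comparison with $z$ gives
$$
\int_B|\nabla z_j|^2\leq\int_B|\nabla z|^2,\qquad\int_B\tr\varrho(\nabla z_j^T\nabla z_j-G)\leq{1\over j}\int_B|\nabla z|^2.
$$
By the Courant--Lebesgue lemma, a subsequence converges uniformly and weakly in $W^{1,2}$ to a map $\xi h$. By convexity, $\tr\varrho((\xi\nabla h)^T(\xi\nabla h)-G)=0$ a.e., which is the claim.
\end{proof}

Now let $p>2$. Lemma \ref{thick} and Theorem \ref{approx} give
\begin{equation}\label{hat}
E^+(w)\leq\int_\Sigma\widehat W(\nabla w)\qquad\text{for all }w\in\A.
\end{equation}

Let $v$ be a smooth embedding and let $\delta>0$. For $x_0\in\Sigma$ put $\xi:=(1+\delta)\nabla v(x_0)$. Choose a Lipschitz map $z$ with boundary values $\xi x$ such that the mean of $\widehat W(\nabla z)$ over $B$ is at most $\Q W_0(\xi)+\delta$. Let $h$ be given by Lemma \ref{short}.

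For small $r$ we have $\nabla v^T\nabla v\leq\xi^T\xi$ on $B(x_0,r)$. Since $\widehat W$ is monotone, the map
$$
x\mapsto v\Big(x_0+r\,h\Big({x-x_0\over r}\Big)\Big)
$$
has mean $\widehat W$-energy at most $\Q W_0(\xi)+\delta$ on this disc. Make this replacement on finitely many disjoint discs, of radius less than $\delta$, that cover $\Sigma$ up to measure $\delta$. The resulting map $w_\delta$ lies in $\A$. As $\delta\to0$, we have $w_\delta\to v$ uniformly and
$$
\limsup_{\delta\to0}\int_\Sigma\widehat W(\nabla w_\delta)\leq\int_\Sigma\Q W_0(\nabla v).
$$
By (\ref{hat}), $E^+(v)\leq\int\Q W_0(\nabla v)$. A second application of Theorem \ref{approx} extends this inequality to all $v\in\A$. The recovery sequences come, by diagonalization, from the diffeomorphisms built in Lemma \ref{thick}.\hfill$\square$

\appendix

\section{Proof of Proposition \ref{sharp}}

Take $\Sigma=\{|x|<5\}$ and $v(re^{i\theta}):=(\rho(r)e^{i\theta},z(r))$. The profile $(\rho,z)$ is piecewise affine and passes through
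$$
(0,0),\quad(1,0),\quad(1,-1),\quad(0,-1),\quad(0,1),\quad(1,1)\qquad\text{at }r=0,1,\dots,5.
$$
So the annuli $\{2<r<3\}$ and $\{4<r<5\}$ are mapped onto a lower and an upper disc. These are joined by a segment that pierces the middle disc $v(\{r<1\})$.

\subsection{Upper bound}
For small $\delta$, define $v_\delta$ on $\{r\geq2\delta\}$ by the profile through
$$
(2\delta,0),\quad(1,0),\quad(1,-1),\quad(\delta,-1),\quad(\delta,1),\quad(1,1)\qquad\text{at }r=2\delta,1,\dots,5.
$$
On $\{r\leq2\delta\}$, let $v_\delta$ be the rotationally symmetric conformal parametrization of the surface of revolution whose profile passes through
$$
(0,2),\quad(2,2),\quad(2,\tfrac12),\quad(2\delta,\tfrac12),\quad(2\delta,0).
$$
The Dirichlet energy of this last piece is twice its area, which is bounded. So the $v_\delta$ are Lipschitz embeddings, bounded in $W^{1,2}$, and they converge to $v$ in $L^2$. By Theorem \ref{approx} with an exponent greater than $2$, each $v_\delta$ is a $W^{1,2}$-limit of smooth embeddings. Lemma \ref{thick} now gives
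$$
E^+(v)\leq\liminf_{\delta\to0}\int_\Sigma\widehat W(\nabla v_\delta)<+\infty.
$$

\subsection{A linking argument}
Fix a small $\delta>0$ and let $D:=\{r\leq\delta\}$. Let $\gamma$ be a path in $\{2\leq r<5\}$ from the lower annulus to the upper one. Let $w$ be a continuous map that is within $\delta/10$ of $v$ on $\gamma\cup\partial D$.

Extend $w(\gamma)$ by a downward vertical half-line at its lower end and an upward one at its upper end. The resulting curve links $w(\partial D)$ once, as the corresponding curve does for $v$. Therefore:
\begin{itemize}
\item[(L)] if $w(D)\cap w(\gamma)=\emptyset$, then $w(D)$ meets one of the two half-lines.
\end{itemize}
If $w$ is also close to $v$ on $D$, then $w(D)$ meets neither half-line, so $w$ is not injective. Hence $v\notin\A$.

\subsection{Lower bound for $p=2$}
Let $(v_k)$ satisfy (\ref{slice}). Mollify each $v_k$ slightly on $\{r\leq4.9\}$, so that the images of $\{r\leq1\}$ and $\{2\leq r\leq4.9\}$ stay disjoint and the $W^{1,2}$-error tends to $0$. Call the result $w_k$.

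Along a subsequence, $w_k\to v$ uniformly on $\partial D$ for some arbitrarily small $\delta$. We may also assume uniform convergence on two circles in each of the two annuli, one with $\rho<1/4$ and one with $\rho>3/4$. Call a ray {\em good} if $|w_k-v|<\delta/10$ on its part in $\{2\leq r\leq4.9\}$. By interpolation between $L^2$ and $W^{1,2}$ along the rays, the angles of the other rays form a set whose measure tends to $0$.

Any point of the lower annulus on a good ray can be joined to any point of the upper annulus on a good ray, by a path made of good rays and one of the chosen circles. By (L), the horizontal projection of $w_k(D)$ contains the projected images of all such lower points, or else those of all such upper points. By degree theory, the projected image of each annulus covers $\{1/4<\rho<3/4\}$, which has area $\pi/2$.

Let $Z_k$ be the union of $D$ and the rays that are not good, within $\{r\leq4.9\}$. The projection of $w_k(Z_k)$ then has area at least $\pi/2$, so
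$$
\int_{Z_k}|\nabla w_k|^2\geq2\int_{Z_k}Jw_k\geq\pi.
$$
Letting $\delta\to0$ diagonally, we get sets $Z_k$ with $|Z_k|\to0$ and $\liminf\int_{Z_k}|\nabla v_k|^2\geq\pi$.

By the decomposition lemma of \cite{fmp}, a subsequence of $(v_k)$ agrees, outside sets of vanishing measure, with a sequence that has the same weak limit and whose squared gradients are equi-integrable. Together with \cite{af}, this gives
$$
\liminf\int_{\Sigma\setminus Z_k}\Q W_0(\nabla v_k)\geq\int_\Sigma\Q W_0(\nabla v).
$$
On $Z_k$ we use $W_0(\xi)\geq C|\xi|^2$. We conclude that $E^-(v)\geq\int_\Sigma\Q W_0(\nabla v)+C\pi$.\hfill$\square$

\end{document}
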